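\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\D{\mathbb D}
\def\bL{\mathbf L}\def\bE{\mathbf E}\def\cP{\mathcal P}\def\fb{\mathfrak b}
\def\hX{\widehat X}\def\hT{\widehat T}\def\ho{\hat\omega}
\def\ddb{\sqrt{-1}\partial\bar\partial}
\def\tr{\operatorname{tr}}\def\Ric{\operatorname{Ric}}\def\Aut{\operatorname{Aut}}
\def\MA{\operatorname{MA}}\def\lct{\operatorname{lct}}\def\gr{\operatorname{gr}}
\def\DHm{\mathrm{DH}}\def\reg{\mathrm{reg}}

\begin{document}
\title{Existence of K\"ahler-Ricci solitons on K-polystable Fano fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

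\begin{abstract}
We prove that a polarized Fano fibration with klt singularities carries a K\"ahler-Ricci shrinker if and only if it is K-polystable, and that the shrinker is unique up to automorphisms. When the total space is smooth, the metric is smooth and complete. This establishes the Yau-Tian-Donaldson conjecture of Sun and Zhang.
\end{abstract}
\maketitle
{\footnotesize\tableofcontents}

\section{Introduction}
K-polystability decides which Fano manifolds carry K\"ahler-Einstein metrics \cite{CDS,Ti} and K\"ahler-Ricci solitons \cite{DS}. Following \cite{SSY}, Y.~Li \cite{Li} extended the existence theorem for solitons to smoothable $\Q$-Fano varieties. Smoothability was removed by Han-Li \cite{HL} and Blum-Liu-Xu-Zhuang \cite{BLXZ}. Together with the work of Berman-Witt Nystr\"om \cite{BWN}, this settles the compact case.

Sun-Zhang \cite{SZ} showed that every complete shrinking K\"ahler-Ricci soliton lives on a polarized Fano fibration. They conjectured that such a fibration, possibly singular, carries a shrinker, unique up to automorphisms, exactly when it is K-polystable. For smooth shrinkers, Esparza-Zhang \cite{EZ} proved uniqueness and the necessity of K-polystability; see also \cite{CE}. Existence is known for Fano cones (see the references in \cite{SZ}), in toric and related cases \cite{CHTX,WZ}, and on resolutions of cones when the Ding functional is assumed proper \cite{Pr}. In this article we prove the conjecture.

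We first fix the definitions. A \emph{polarized Fano fibration} $(\pi:X\to Y,\xi)$ consists of the following data.
\begin{itemize}
\item A klt variety $X$ of dimension $n$ and a projective morphism $\pi$ to an affine variety $Y$, with $\pi_*\mathcal O_X=\mathcal O_Y$ and $-K_X$ relatively ample.
\item An effective action of a torus $T$, and a \emph{Reeb vector} $\xi$ in the Lie algebra of its compact part. This means that the weight of every nonconstant eigenfunction on $Y$ is positive on $\xi$.
\end{itemize}
Then $Y$ has a unique fixed point $o$. Write $R_m=H^0(X,-mK_X)=\bigoplus_\alpha R_{m,\alpha}$ for the weight decomposition under the canonical linearization. Let $\gamma^\zeta_t$ be the real flow in $T$ that multiplies $|s|^2$ by $e^{t\langle\alpha,\zeta\rangle}$ for $s\in R_{m,\alpha}$. Let $V$ be the generator of $\gamma^\xi_t$.

A \emph{special test configuration} is a $T\times\C^*$-equivariant Fano fibration $\mathcal X\to\mathcal Y$, flat over $\mathbb A^1_\tau$, which is $(X\to Y)\times\C^*$ over $\tau\neq0$ and whose central fibre $(X_0\to Y_0,\xi)$ is a polarized Fano fibration. For $s\in R_m$, let $\lambda(s)$ be its order along $X_0$ as a section of $-mK_{\mathcal X/\mathbb A^1}$. Choose bases $s_{\alpha,i}$ of $R_{m,\alpha}$ adapted to $\lambda$. The Futaki invariant is the derivative of the weighted volume of $X_0$ in the direction of the $\C^*$-action. Up to a positive factor it is
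\[
\operatorname{Fut}_\xi(\mathcal X)=-\lim_{m\to\infty}m^{-n-1}\sum_{\alpha,i}e^{-\langle\alpha,\xi\rangle/m}\lambda(s_{\alpha,i}).
\]

\begin{definition}[\cite{SZ}]
$(X,\xi)$ is K-polystable if $\operatorname{Fut}_\xi(\mathcal X)\ge0$ for all special test configurations, with equality only for the products induced by one-parameter subgroups of $\Aut(X,\xi)$.
\end{definition}

A metric $\varphi$ on $-K_X$ defines a measure $e^{-\varphi}$. Its Hamiltonian $f$ is defined by $L_Ve^{-\varphi}=-fe^{-\varphi}$.

\begin{definition}
A shrinker on $(X,\xi)$ is a locally bounded psh metric $\varphi$ on $-K_X$, invariant under the compact torus generated by $\xi$, with the following properties. The form $\omega=\ddb\varphi$ is a smooth K\"ahler metric on $X_\reg$, the sublevel sets of $f$ are relatively compact in $X$, and
\begin{equation}\label{eq}
e^{-f}\omega^n=e^{-\varphi}.
\end{equation}
\end{definition}

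Thus $\Ric(\omega)+\ddb f=\omega$. By \cite{CZ}, every smooth complete shrinking gradient K\"ahler-Ricci soliton satisfies this definition.

\begin{theorem}\label{main}
A polarized Fano fibration $(\pi:X\to Y,\xi)$ admits a shrinker if and only if it is K-polystable. The metric $\omega$ is unique up to $\Aut(X,\xi)$ and satisfies $|\partial f|^2_\omega\le f+n$. In particular, it is complete when $X$ is smooth.
\end{theorem}

The proof is arranged as follows. In Section 2 we pass to a second quotient $Z$ of the anticanonical cone of $X$. It is a compact log Fano pair, and the weight $e^{-f}$ becomes a weight on its moment polytope that vanishes on a face. The idea of changing the quotient comes from Sasaki geometry; see \cite{AJL}.

In Section 3 we turn K-polystability into an inequality for valuations on $Z$, adapting \cite{LXZ,BLXZ}. In Section 4 we deduce a properness statement that is uniform for truncations of the weight. The argument uses a destabilizing ray, as in \cite{BBJ,DZ}. We extract an exactly destabilizing valuation from the ray, so no notion of uniform stability is needed.

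In Section 5 we solve the soliton equation on a sequence of compactifications of $X$ and prove uniform estimates. Wang-Zhu \cite{WZ} used such an exhaustion for certain toric manifolds and $\mathbf G$-manifolds. Section 6 takes the limit. Section 7 proves uniqueness and the converse. It contains a short treatment of the equality case in Berndtsson's theorem \cite{Be} for unbounded metrics; see \cite{LSWZ} for related work.

We add three remarks on Theorem \ref{main}. First, the theorem of \cite{Li} is the case where $Y$ is a point and $X$ is smoothable. Second, existence uses only test configurations equivariant under a maximal torus, while the converse covers all those preserving $\xi$. So K-polystability does not depend on $T$. Third, for singular $X$ we prove that curves leaving every compact subset of $X$ have infinite length, but we do not study the metric completion at the singular points.

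\section{Preliminaries}
All metrics are invariant under the compact torus. A \emph{subgeodesic} is a path of metrics $\phi_t$ such that $\phi_{\operatorname{Re}\tau}$ is jointly psh.

\subsection{Two quotients of a cone}
Put $R=\bigoplus_{m\ge0}R_m$ and $\hX=\operatorname{Spec}R$. This is a crepant contraction of the total space of $K_X$, so it is klt and has a holomorphic volume form $\Theta$. The torus $\hT=\C^*\times T$ acts on it, and the weights $\chi=(m,\alpha)$ span a cone $\sigma$. The form $\Theta$ has weight $\chi_0=(1,0)$. The fixed locus of the first factor is $Y$, and $X=(\hX\setminus Y)/\C^*$.

Fix a primitive integral Reeb vector $\eta$. (If $Y$ is a point, take $\eta=0$; the compactification below is then $X$ itself.) Put $\hat\eta=(1,\epsilon_0\eta)$, with $\epsilon_0>0$ rational and so small that $\deg\chi:=\langle\chi,\hat\eta\rangle$ is positive on $\sigma\setminus0$. The quotient $Z=\operatorname{Proj}(R,\deg)$, with its branch divisor $\Delta_Z$, is a log Fano pair \cite{Ko}. With $H=-(K_Z+\Delta_Z)$ we have $H^0(Z,kH)=\bigoplus_{\deg\chi=k}R_\chi$ for divisible $k$. The moment polyhedra of $X$ and $Z$ are
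\[
P=\sigma\cap\{m=1\},\qquad Q=\sigma\cap\{\deg=1\}.
\]

Let $\cP$ be the set of psh metrics on $H$. We view them as psh functions on $\hX$ with $\phi\circ\gamma_t^{\hat\eta}=\phi+t$, and put $\Omega_\phi=\{\phi<0\}$. A psh metric $\varphi$ on $-K_X$ is also a psh function on $\hX$. The \emph{gauge} of $\Omega_\varphi=\{\varphi<0\}$ is
\[
\phi(z)=\inf\{t:\gamma^{\hat\eta}_{-t}z\in\Omega_\varphi\}.
\]
By Kiselman's minimum principle, $\phi\in\cP$, and subgeodesics go to subgeodesics. We have $\Omega_\phi=\Omega_\varphi$.

For $s\in R_\chi$, integration along the two kinds of $\C^*$-orbits gives
\begin{equation}\label{norm}
\|s\|_\phi^2:=\int_{\Omega_\phi}|s|^2|\Theta|^2=\frac{c_Z}{\deg\chi+1}\int_Z|s|^2e^{-(\deg\chi+1)\phi}=\frac{c_X}{m+1}\int_X|s|^2e^{-(m+1)\varphi}.
\end{equation}

A \emph{polydisc} is a set $B=\{|s_i|<1\}$, where the $s_i$ are finitely many eigenfunctions whose only common zero is the vertex. Its gauge is $\phi_B=\max_i\log|s_i|^2/\deg s_i$. Every $\phi\in\cP$ is a decreasing limit of such gauges \cite{CGZ,BE}. Fix a polydisc $B_*$ with gauge $\phi_*$, and put
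\[
\bL(\phi)=-\log\big(\|1\|^2_\phi/\|1\|^2_{\phi_*}\big).
\]
For a metric $\varphi$ on $-K_X$, $\bL(\varphi)$ means $\bL$ of its gauge.

Call $\phi$ \emph{tame} if $e^{-p(\phi-\phi_*)}$ is integrable against $e^{-\phi_*}$ for every $p$. We use two standard theorems, applied on a resolution of $Z$.
\begin{itemize}
\item[(B)] $\bL$ is convex along subgeodesics \cite{Be,BBEGZ}. If the $\phi_t$ are tame, then $\log\det(\|\cdot\|^2_{\phi_t}|_{R_\chi})$ is concave in $t$ for every $\chi$. This is positivity of direct images \cite{BP,PT}, since $R_\chi$ is an orthogonal summand of a space of adjoint sections.
\item[(DK)] If $\phi_k\to\phi$ in $L^1$ and $\phi$ is tame, then $e^{-p(\phi_k-\phi_*)}\to e^{-p(\phi-\phi_*)}$ in $L^1(e^{-\phi_*})$ for every $p$ \cite{DK}.
\end{itemize}

\subsection{Compactifications of $X$}
Let $\bar X$ be the quotient of $(X\times\C)\setminus(\pi^{-1}(o)\times0)$ by $\C^*$ acting through $(\eta,1)$. Then $\bar X=X\cup D_\infty$ is projective, and $D_\infty$ is a semiample $\Q$-Cartier divisor. For $j$ at least some $j_0$, the pair $(\bar X,(1-j)D_\infty)$ is sub-klt and $L_j=-K_{\bar X}+(j-1)D_\infty$ is ample. The sections of $mL_j$ are $\bigoplus_{\langle\alpha,\eta\rangle\le mj}R_{m,\alpha}$, and the moment polytope of $L_j$ is $P_j=P\cap\{\langle\alpha,\eta\rangle\le j\}$.

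For a polydisc $B$ whose functions $s_i$ have weights $(m_i,\alpha_i)$, put
\[
\varrho_B=\max\Big(0,\max_{m_i=0}\frac{\log|s_i|^2}{\langle\alpha_i,\eta\rangle}\Big),\qquad
\psi_{B,j}=\max_{m_i>0}\Big(\frac{\log|s_i|^2}{m_i}+\Big(j-\frac{\langle\alpha_i,\eta\rangle}{m_i}\Big)\varrho_B\Big).
\]
For large $j$, $\psi_{B,j}$ is a continuous psh metric on $L_j$, and its domain contains $B$. On $\{\varrho_B>0\}$ it has slope $j$ along $\gamma^\eta$. So for a section $s$ of $mL_j$ that is an eigenfunction, $|s|^2e^{-m\psi_{B,j}}$ is nonincreasing along this flow there. Hence
\begin{equation}\label{sup}
\sup_{\Omega_{\psi_{B,j}}}|s|=\sup_B|s|\qquad(s\in R_\chi,\ \chi\in\R_{>0}P_j).
\end{equation}

Write $\psi_j,\varrho$ for the case $B=B_*$, so that $\psi_j=\psi_{j_0}+(j-j_0)\varrho$. Let $U\Subset X$ be the set where the functions $s_i$ with $m_i=0$ have modulus less than $1$. Then $B_*\subset\Omega_\varphi$ if and only if $\varphi\le\psi_{j_0}$ on $U$. We also fix smooth semipositive metrics $\bar\psi_j$ on $L_j$ whose curvatures $\theta_j$ increase with $j$.

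\begin{lemma}\label{growth}
Let $\varphi$ be a locally bounded psh metric on $-K_X$, smooth on $X_\reg$, and let $\zeta$ be a Reeb vector. The Hamiltonian $f^\zeta$ tends to $+\infty$ at infinity if and only if $\varphi\ge\psi_i-C_i$ for every $i$.
\end{lemma}
\begin{proof}
Write a point outside $U$ as $\gamma^\zeta_tx$ with $x\in\partial U$. Then $\varrho$ is comparable to $t$. The function $u(t)=(\varphi-\bar\psi_{j_0})(\gamma_t^\zeta x)$ has $u(0)$ bounded and $u'=f^\zeta+O(1)$, and $f^\zeta$ increases along the flow. So $u(t)/t\to\infty$ uniformly if and only if $f^\zeta\to\infty$ uniformly.
\end{proof}

\subsection{The weighted energy}
Fix coordinates $z$ at a point of a smooth birational model of $\hX$, and a monomial order. The pairs $(\chi,\beta)$, where $\beta$ is the leading exponent of some $s\in R_\chi$, span an Okounkov cone $\Sigma$ over $\sigma$. Lebesgue measure on its slices projects to the Duistermaat-Heckman measures $\DHm$ of $P$ and $Q$.

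For a bounded neighbourhood $\Omega$ of the vertex, the Chebyshev transform \cite{WN}
\[
c_\Omega(\chi,\beta)=\lim_k\tfrac1k\log\inf\{\sup\nolimits_\Omega|s|^2:\ s\in R_{k\chi},\ s=z^{k\beta}+\text{higher terms}\}
\]
is finite, convex and homogeneous on the interior of $\Sigma$. If $\Omega=\Omega_\varphi$ for a continuous metric $\varphi$ on $L_j$, the same holds over $\R_{>0}P_j$.

Let $e_\Omega(\chi)$ be the mean of $c_{B_*}-c_\Omega$ on the fibre over $\chi$. It is the limit of the logarithm of the volume ratio of the two sup-norm unit balls in $R_{k\chi}$, divided by $k\dim R_{k\chi}$. So it is independent of the choices, and we may also compute it with coordinates on a model of $Z$. For $\phi\in\cP$ put
\[
e_\phi=\inf\{e_{\Omega_{\phi'}}:\ \phi'\ge\phi,\ \phi'\in\cP\text{ continuous}\}.
\]

Let $g\ge0$ be a continuous function on the moment polytope of $(Z,H)$ or $(\bar X,L_j)$. We recall the following from \cite{BWN,HL}. The operator $\MA_g(\varphi)=g(\text{moment map})(\ddb\varphi)^n$ has a primitive $E_g$. This functional is increasing, concave, upper semicontinuous, continuous along decreasing sequences, and affine on bounded geodesics. For continuous psh metrics,
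\begin{equation}\label{BB}
E_g(\varphi)-E_g(\varphi')=\int g\,(e_{\Omega_\varphi}-e_{\Omega_{\varphi'}})\,\DHm .
\end{equation}
This is the quantization formula of \cite[\S4]{BWN} combined with \cite{WN}. For monomial $g$ it is the theorem of \cite{BB} on the fibrations of \cite[\S2.1]{HL}, and both sides are linear and continuous in $g$.

Let $\mu$ be the probability measure on $P$ proportional to $e^{-\langle\alpha,\xi\rangle}\DHm$, and let $b$ be its barycenter. Given a sequence $\xi_j\to\xi$, let $\mu_j=g_j\DHm$ be the probability measure on $P_j$ with $g_j$ proportional to $e^{-\langle\alpha,\xi_j\rangle}$. Put
\[
\bE(\phi)=\int e_\phi\,d\mu,\qquad \bE_j(\phi)=\int e_\phi\,d\mu_j,\qquad E^j(\varphi)=E_{g_j}(\varphi)-E_{g_j}(\psi_j).
\]
The last functional is defined for psh metrics on $L_j$.

When integrating homogeneous functions we may move these measures radially to $Q$. Then $\mu$ becomes $g\,\DHm$, where
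\[
g=\text{const}\cdot m^{-n-2}e^{-\langle\alpha,\xi\rangle/m}
\]
is continuous on $Q$ and positive in its interior. The images of the $\mu_j$ converge to this measure in total variation. We write $\tilde\mu$ for its lift to the slice $\Sigma_1=\Sigma\cap\{\deg=1\}$.

Geodesics between unbounded metrics are defined as decreasing limits of bounded geodesics.

\begin{lemma}\label{energy}
\begin{enumerate}
\item $\bE$ and $\bE_j$ are increasing, continuous along decreasing sequences, upper semicontinuous, and affine on geodesics whose endpoints have finite energy.
\item If $\phi_k\to\phi$ in $L^1$ and $j_k\to\infty$, then $\limsup\bE_{j_k}(\phi_k)\le\bE(\phi)$.
\item Composition with $\gamma_t^\zeta$ adds $t\langle\chi_0,\zeta\rangle$ to $\bL$ and $t\langle b,\zeta\rangle$ to $\bE$. The same holds for $\bE_j$ and $E^j$ with the barycenter of $\mu_j$.
\item $E^j(\psi_{B,j})=\bE_j(\phi_B)$. If $\phi$ is the gauge of a psh metric $\varphi$ on $L_j$, then $E^j(\varphi)\le\bE_j(\phi)$.
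\end{enumerate}
\end{lemma}
\begin{proof}
If $\phi'>\phi$ is continuous and $\phi_k\to\phi$, then $\phi_k\le\phi'$ for large $k$ by Hartogs' lemma. Since $e_{\phi'}$ is bounded on $Q$, this gives (2) and the continuity statements in (1).

For bounded $\phi$ we have $|e_\phi|\le\sup|\phi-\phi_*|$ on $Q$. So affineness follows from \eqref{BB} by approximating the weight in $L^1$, and it passes to decreasing limits. Part (3) follows from the definitions.

The equality in (4) follows from \eqref{sup} and \eqref{BB}. For continuous $\varphi$ the inequality holds because $\Omega_{\phi'}\subset\Omega_\varphi$ whenever $\phi'\ge\phi$. The general case is a decreasing limit.
\end{proof}

\subsection{Valuations}
We consider $\hT$-invariant valuations $v$ on $Z$ with finite log discrepancy $A(v)=A_{Z,\Delta_Z}(v)$. They extend to $R$ by putting $v(s)=v(s^k)/k$ for eigenfunctions. Let $G_v\ge0$ be the concave transform of $v$ on $\Sigma_1$ \cite{BlJ}, and put
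\[
S(v)=\int G_v\,d\tilde\mu .
\]
We call $v$ \emph{linear} if $v=\langle\chi,\zeta\rangle$ on each $R_\chi\setminus0$ for some $\zeta$. In that case $A(v)=\langle\chi_0,\zeta\rangle$.

Suppose $v$ is quasi-monomial. Take coordinates $z_i$ at a general point of its center on a smooth model, in which $v$ is monomial with weights $a_i\ge0$. Put $\D_t=\{|z_i|^2\le e^{-a_it}\}$, after scaling the coordinates. If monomials are ordered first by their $a$-weight, then $G_v(\chi,\beta)=\langle a,\beta\rangle$. We call such an order \emph{adapted}.

\begin{lemma}\label{slope}
\begin{enumerate}
\item If $\phi_t\le\phi_*$, and $\phi_t-\phi_*\le-\kappa t+O(1)$ on $\D_t$, then
\[
\limsup_{t\to\infty}\bE(\phi_t)/t\le\int\min(0,G_v-\kappa)\,d\tilde\mu .
\]
\item If $\bE(\phi)>-\infty$, then $\phi$ is tame.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By Dini's lemma we may assume each $\phi_t$ is continuous. Use an adapted order. If $s=z^\beta+\cdots$ has degree $k$, Cauchy's estimate on $\D_t$ gives
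\[
1\le e^{t\langle a,\beta\rangle}\sup_{\D_t}|s|^2\le e^{t\langle a,\beta\rangle+k(C-\kappa t)}\sup_{\Omega_{\phi_t}}|s|^2 .
\]
So $c_{B_*}-c_{\Omega_{\phi_t}}\le\min(0,\,c_{B_*}+C+t(G_v-\kappa))$ on $\Sigma_1$. Divide by $t$ and apply Fatou's lemma.

(2) Assume $\phi\le\phi_*$. The multiplier ideals of $p\phi$ on an equivariant resolution are invariant. If one of them is nontrivial, then $\phi$ has a Lelong number $\kappa>0$ along some invariant divisor $v$. Since $H$ is ample, $\inf G_v=0$. Applying (1) to the constant path $\phi_t=\phi$ gives $0\le\int\min(0,G_v-\kappa)\,d\tilde\mu<0$, which is absurd. So all these ideals are trivial, and H\"older's inequality finishes the proof.
\end{proof}

\begin{lemma}\label{dict}
\begin{enumerate}
\item For every special test configuration of $X$ there is an invariant divisorial or trivial valuation $v$ on $Z$ with $\lambda=v-A(v)\deg$. Its Futaki invariant is a positive multiple of $A(v)\deg b-S(v)$.
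\item If an invariant divisorial valuation induces a special degeneration of $(Z,\Delta_Z)$, then a positive multiple of it arises in this way.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\widehat{\mathcal X}$ be the anticanonical cone of $\mathcal X$. Then $\lambda$ is the restriction to $\hX$ of the order along the central fibre $\hX_0$. Its restriction $v$ to $\C(Z)$ is divisorial or trivial, and $\lambda=v+c\deg$ for a constant $c$. The order of $\Theta\wedge d\tau$ along $\hX_0$ is $A(v)+c$; see \cite[\S4]{BHJ}. This is the tautological volume form of $\widehat{\mathcal X}$, so $c=-A(v)$.

The sums defining $\operatorname{Fut}_\xi$ converge to a positive multiple of $\int(A(v)-G_v)\,d\tilde\mu$. Their tails are negligible, because $|\lambda|\le C\deg$ and $\dim R_\chi$ grows polynomially.

(2) Scale $v$ so that $\lambda=v-A(v)\deg$ is integral on $R$. The domain $\gr_vR$ is finitely generated, because a Veronese subring is. Let $\widehat{\mathcal X}$ be the spectrum of the Rees algebra of $\lambda$. Let $\mathcal X$ and $\mathcal Z$ be its Proj for the gradings $m$ and $\deg$, and let $\mathcal Y$ be the spectrum of the part with $m=0$.

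Since $\gr_vR$ has the same weights as $R$, the torus $\hT$ acts generically freely on $\hX_0$. So the two Seifert bundles, over $\mathcal X$ and over $\mathcal Z$, have no vertical branch divisor. The pair $(\mathcal Z,\Delta_{\mathcal Z}+Z_0)$ is plt. Hence so is $(\widehat{\mathcal X},\hX_0)$ away from the vertices, and hence so is $(\mathcal X,X_0)$. Thus $X_0$ is klt.

The form $\Theta\wedge d\tau$ has order zero along $\hX_0$, so it identifies $\mathcal O_{\mathcal X}(1)$ with $-K_{\mathcal X/\mathbb A^1}$. By Kawamata-Viehweg vanishing, $H^0(X_0,\mathcal O)=\gr_vR_0$, and $\xi$ is a Reeb vector for this ring.
\end{proof}

\section{K-polystability and valuations}
In Sections 3--6 we assume that $(X,\xi)$ is K-polystable. We enlarge $T$ to a maximal torus of the linear algebraic group $\Aut(X,\xi)$. Product test configurations give $b=\chi_0$. So $\tilde\mu$ is a probability measure, and the Futaki invariant is a positive multiple of $A(v)-S(v)$.

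If this invariant vanishes, then $X_0\cong X$. By maximality of $T$, the $\C^*$-action on $X_0$ factors through $T$, so $v$ is linear. The aim of this section is to extend this to all valuations.

\begin{theorem}\label{val}
Every invariant valuation with $A(v)<\infty$ satisfies $A(v)\ge S(v)$. Equality holds only if $v$ is linear.
\end{theorem}

A \emph{complement} is an effective $\Gamma\sim_\Q H$ with $(Z,\Delta_Z+\Gamma)$ lc. It is \emph{special} for a log smooth model $(W,E)$ if its strict transform dominates an effective ample $\Q$-divisor that contains no stratum of $E$. We use the following results.
\begin{itemize}
\item[(F1)] If $v$ is monomial on $(W,E)$ and is an lc place of a special complement, then the graded section ring of $v$ is finitely generated and the degeneration of $(Z,\Delta_Z)$ is klt \cite[Theorem 4.2]{LXZ}. If moreover the weights of $v$ are $\Q$-independent, then the nearby monomial valuations have the same graded ring, with the same generators \cite[Lemma 2.10]{LX}.
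\item[(F2)] Let $Z'$ be $\Q$-factorial of Fano type. There is $\epsilon>0$, depending only on the dimension and the coefficients of the effective divisors $\Delta'$ and $F$, such that $(Z',\Delta'+F)$ has a complement whenever $(Z',\Delta'+(1-\epsilon)F)$ has one \cite[Lemma 3.2]{LXZ}.
\item[(F3)] On a klt pair, a finite log canonical threshold of a graded sequence of ideals is computed by a quasi-monomial valuation \cite{Xu}.
\end{itemize}

An invariant quasi-monomial valuation is toroidal on the product of a toric variety with a model of the rational quotient. So it is monomial, with $\Q$-independent weights, on some equivariant log smooth model $\rho:(W,E)\to Z$.

\begin{lemma}\label{special}
Let $v$ be such a valuation. Suppose that for every invariant effective $G\sim_\Q H$ there are $c>0$ and complements $\Gamma_k\ge cG$ with $A_{Z,\Delta_Z+\Gamma_k}(v)\to0$. Then $v$ is an lc place of a special complement for $(W,E)$.
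\end{lemma}
\begin{proof}
The first part follows \cite[Lemma 3.1]{LXZ}. Decrease $c$ so that $(Z,\Delta_Z+cG)$ is log Fano. On the cone of monomial valuations containing $v$, the functions $A_{Z,\Delta_Z+\Gamma_k}$ are convex and homogeneous, and they lie between $0$ and $A$. So they are uniformly Lipschitz near $v$.

Fix $\epsilon>0$. Diophantine approximation \cite[Lemma 2.7]{LX} gives monomial divisors $F_i$, spanning a cone that contains $v$, whose weight vectors are within $\epsilon$ of multiples of that of $v$. Thus $A_{Z,\Delta_Z+\Gamma_k}(F_i)<C\epsilon$ for large $k$. By \cite{BCHM} we can extract exactly the $F_i$ on a $\Q$-factorial model of Fano type. For small $\epsilon$, (F2) gives a complement $\Gamma\ge cG$ having every $F_i$ as an lc place. By convexity, $v$ is an lc place too.

Now write $\rho^*(NH)\sim M+F$, with $M$ very ample and linearized, and $F$ effective and invariant. Choose an invariant $M_0\in|M|$ not containing the center of $v$. Apply the first part to $G=\rho_*(M_0+F)/N$, and replace $M_0$ in $\Gamma$ by a general member of $|M|$. The pair stays lc by semicontinuity of the log canonical threshold, and $v(\Gamma)$ does not change. The new complement is special.
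\end{proof}

For divisible $k$, choose rational numbers $g_{k,\chi}\ge0$ with $\sum_{\deg\chi=k}g_{k,\chi}\dim R_\chi=1$. We take $h^0(kH)g_{k,\chi}$ uniformly asymptotic to the normalized weight $g(\chi/k)$. Bases $s_{\chi,i}$ of the spaces $R_\chi$ give invariant \emph{basis type divisors}
\[
D=\frac1k\sum_{\chi,i}g_{k,\chi}\operatorname{div}(s_{\chi,i})\sim_\Q H .
\]
Let $S_k(v)$ be the maximum of $v(D)$; it is attained by bases adapted to $v$. Then
\begin{equation}\label{Sk}
S_k(v)\to S(v),\qquad S_k(v)\le(1+\epsilon_k)S(v),
\end{equation}
with rational $\epsilon_k\to0$ independent of $v$.

Indeed, as in \cite[\S2]{BlJ}, the convergence is equidistribution on $\Sigma_1$, and $S_k(v)$ is bounded by a Riemann sum of $gG_v$. Concavity and the positivity of $g$ in the interior give $\max G_v\le CS(v)$. Concave functions with values in $[0,1]$ are equicontinuous on compact subsets of the interior, so the Riemann sums converge uniformly in $v$ relative to $S(v)$.

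\begin{proof}[Proof of Theorem \ref{val}]
\emph{Step 1: the inequality.} Suppose $A(v)<S(v)$. For large $k$, a basis type divisor $D$ adapted to $v$ has $\delta:=\lct(D)<(1+\epsilon_k)^{-1}$.

Take an equivariant log resolution $\rho:W\to Z$ of $\Delta_Z+D$, with an effective exceptional $F$ such that $\rho^*H-F$ is ample. Let $G$ be the image of a general $\Q$-divisor in this ample class. For small $\epsilon>0$, the threshold $t=\lct(Z,\Delta_Z+\epsilon G;D)$ is computed by one of the invariant divisors $E\subset W$ that compute $\delta$.

Adding a general divisor to $\epsilon G+tD$ gives a special complement with $E$ as an lc place. By (F1) and Lemma \ref{dict}, $E$ gives a special test configuration of $X$. But by \eqref{Sk},
\[
A(E)=\delta\operatorname{ord}_E(D)\le\delta(1+\epsilon_k)S(E)<S(E).
\]
This contradicts K-polystability.

\emph{Step 2: equality for quasi-monomial $v$.} By Step 1 and \eqref{Sk}, the pair $(Z,\Delta_Z+(1+\epsilon_k)^{-1}D)$ is lc for every basis type divisor $D$. Here we use that the threshold of an invariant pair is computed by an invariant divisor.

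Given an invariant $G$, defined by an eigensection $s_G$, choose the bases adapted both to $v$ and to the order of divisibility by $s_G$. For a fixed small $c'>0$, a definite proportion of the sections with $\chi/k$ near an interior point of $Q$ is divisible by $s_G^{\lfloor c'k\rfloor}$. So the resulting divisors satisfy $D_k\ge cG$ with $c>0$ independent of large $k$. Also $v(D_k)\to S(v)=A(v)$. Completing $(1+\epsilon_k)^{-1}D_k$ by general divisors, we meet the hypothesis of Lemma \ref{special}.

By (F1), the monomial valuations $w$ near $v$ share a basis of monomials in finitely many eigenfunctions. So $S(w)$ is linear in $w$ near $v$. Thus $A-S$ is linear and nonnegative there, and it vanishes at $v$. Hence it vanishes near $v$. The rational $w$ near $v$ therefore give special test configurations with zero Futaki invariant. They are linear valuations, and so is their limit $v$.

\emph{Step 3: equality for general $v$.} The valuation ideals of a nontrivial $v$ have threshold at most $A(v)$. So (F3) gives a quasi-monomial $w\ge v$ with $A(w)\le A(v)$.

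Extend $w$ trivially to $Z\times\hT$, and restrict it to $Z$ along the action map. The result $w'$ is invariant and agrees with $w$ on eigenfunctions. It is Abhyankar, hence quasi-monomial. Since the action map is smooth, $A(w')\le A(w)$. Therefore
\[
S(w')\ge S(v)=A(v)\ge A(w')\ge S(w').
\]
By Step 2, $w'$ is linear. Moreover $G_v=G_{w'}$ on the interior of $\Sigma_1$. Two valuations $v\le w'$ with the same unweighted $S$-invariant are equal \cite[Proposition 3.15]{BlJ}. So $v=w'$.
\end{proof}

\section{The variational approach and uniform properness}
The strictly convex function $\xi'\mapsto\int_Pe^{-\langle\alpha,\xi'\rangle}\DHm$ has its minimum at $\xi$, because $b=\chi_0$. So for large $j$ the corresponding integral over $P_j$ has a critical point $\xi_j$, and $\xi_j\to\xi$. We use this sequence until the end of Section 6. Each $\mu_j$ then has barycenter $\chi_0$, so $\bL-\bE_j$ and $\bL-E^j$ are $\hT$-invariant.

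\begin{proposition}\label{ray}
Let $\phi_t\le\phi_*$, $t>0$, be a subgeodesic with $\bL(\phi_t)\le-t\le\bE(\phi_t)$. Then there is $\zeta$ with $\langle\chi_0,\zeta\rangle=1$ and $\phi_t\circ\gamma_t^\zeta\le\phi_*$ for all $t$.
\end{proposition}
\begin{proof}
\emph{Step 1: truncation.} The psh metrics $\inf_{t>1}(\phi_t+K(t-1))$ increase almost everywhere to $\phi_1$ as $K\to\infty$, by convexity in $t$. The metric $\phi_1$ is tame. So (DK) gives an integer $K$ with
\[
\int e^{-2(\phi_t-\phi_*)}e^{-\phi_*}\le Ce^{2Kt}\qquad(t\ge1).
\]
Hence the integral of $e^{-\phi_t}$ over $\{\phi_t<\phi_*-2Kt\}$ is bounded. Replace $\phi_t$ by $\max(\phi_t,\phi_*-2Kt)$. We still have $\bE(\phi_t)\ge-t$, and $\int e^{-\phi_t}\ge ce^t$ for large $t$. It suffices to prove the conclusion for the new ray.

\emph{Step 2: a valuation.} Let $W\to Z$ be an equivariant log resolution. Its log discrepancy function $A_W$ satisfies $A_W\le CA$, since the pair is klt. Put $\Phi(x,\tau)=(\phi_{-\log|\tau|^2}-\phi_*)(x)$. This function is quasi-psh on the product of $W$ with the unit disc.

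Its multiplier ideals $\fb_k=\mathcal J(k\Phi)$ are invariant and contain $\tau^{2Kk}$. So $\fb_k=\sum_i\mathfrak a_{k,i}\tau^i$, with invariant ideals $\mathfrak a_{k,i}$ on $W$. Put
\[
B_k(v)=\tfrac1k\min_i\big(v(\mathfrak a_{k,i})+i\big)\le2K .
\]
Demailly's approximation theorem (see \cite{DK,BBJ}) gives, near $\tau=0$ and for divisorial or trivial $v$,
\begin{equation}\label{Dem}
\Phi\le\tfrac1l\log|\fb_l|^2+O(1),\qquad B_l(v)\ge B_k(v)-\frac{A_W(v)+1}{l}.
\end{equation}

Let $F$ be the density of $e^{-\phi_*}$ on $W$. By Step 1, $e^{-\Phi}F$ is not integrable near $\tau=0$. On the other hand $|\fb_k|^2e^{-k\Phi}$ is integrable. By H\"older's inequality, $|\fb_k|^{-2/(k-1)}F^{k/(k-1)}$ is not integrable.

Some divisor on an equivariant log resolution of $\fb_k$ detects this. For large $k$ it lies over $\tau=0$, because $F^{k/(k-1)}$ is integrable. Normalize it to take the value $1$ on $\tau$, and restrict it to $W$. We obtain an invariant divisorial or trivial valuation $v_k$ with
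\[
B_k(v_k)\ge A(v_k)+1-\frac{A_W(v_k)+1}{k}.
\]
In particular $A(v_k)$ is bounded.

The space of semivaluations on $W$ is compact. On it, $A$ is lower semicontinuous and is finite only on valuations \cite{JM,BoJ}, while each $B_l$ is continuous. By \eqref{Dem}, a cluster point $v$ of the $v_k$ is an invariant valuation with
\begin{equation}\label{Bl}
B_l(v)\ge A(v)+1-C/l\qquad\text{for all }l.
\end{equation}

\emph{Step 3: $v$ is linear.} Let $v'\le v$ be the retraction of $v$ to an equivariant log resolution of the ideals $\mathfrak a_{l,i}$. It is invariant and quasi-monomial, and $B_l(v')=B_l(v)$. By \eqref{Dem}, $\phi_t-\phi_*\le-tB_l(v)+O(1)$ on the sets $\D_t$ attached to $v'$. Lemma \ref{slope} and \eqref{Bl} give
\[
-1\le S(v')-B_l(v)\le S(v)-A(v)-1+C/l .
\]
So $A(v)\le S(v)$. By Theorem \ref{val}, $v=\langle\cdot,\zeta'\rangle$ for some $\zeta'$, which is nonnegative on $\sigma$.

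\emph{Step 4.} Take an invariant affine chart of $W$ containing the center of $v$. For $x$ in a small open subset of it and $t\ge0$, the points $\gamma^{\zeta'}_{-t}x$ stay in a compact part of the chart. An eigenfunction $h$ satisfies $|h|^2(\gamma^{\zeta'}_{-t}x)=e^{-tv(h)}|h|^2(x)$. Also $\phi_*\circ\gamma^{\zeta'}_{-t}\le\phi_*$. So \eqref{Dem} gives
\[
\phi_t\circ\gamma^{\zeta'}_{-t}\le\phi_*-tB_l(v)+O_l(1)
\]
on that open set. By compactness of sup-normalized psh metrics, the same bound holds on all of $Z$.

The left side is convex in $t$ and tends to $\phi_*$ as $t\to0$. So we may drop the term $O_l(1)$. Let $l\to\infty$ in \eqref{Bl} and take $\zeta=(A(v)+1)\hat\eta-\zeta'$.
\end{proof}

\begin{theorem}\label{proper}
There is a constant $C_1$ such that, for all large $j$, every $\phi\in\cP$ with $-\infty<\bL(\phi)\le\bE_j(\phi)$ has a $\hT$-translate $\phi'\le\phi_*$ with $\bE_j(\phi')\ge-C_1$.
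\end{theorem}
\begin{proof}
Otherwise there are $j_k\to\infty$ and such metrics $\phi^k$ for which
\[
d_k:=\inf\{-\bE_{j_k}(\phi'):\ \phi'\le\phi_*\text{ a translate of }\phi^k\}\longrightarrow\infty .
\]
Translate so that $\phi^k\le\phi_*$ and $t_k:=-\bE_{j_k}(\phi^k)\le d_k+1$.

Let $\phi^k_t$, $0\le t\le t_k$, be the geodesic from $\phi_*$ to $\phi^k$. It decreases in $t$. By Lemma \ref{energy} and (B),
\[
\bL(\phi_t^k)\le-t=\bE_{j_k}(\phi^k_t).
\]
In particular $-t\le\sup(\phi^k_t-\phi_*)\le0$. The integrals of $\phi^k_t-\phi_*$ against a fixed volume form are convex in $t$ and locally uniformly bounded. By monotonicity, the maps $t\mapsto\phi^k_t\in L^1$ are therefore locally equi-Lipschitz on $(0,\infty)$.

So a subsequence converges, for each $t>0$, to a subgeodesic $\phi_t\le\phi_*$. Lemma \ref{energy}(2) gives $\bE(\phi_t)\ge-t$. Hence $\phi_t$ is tame, and (DK) gives $\bL(\phi_t)\le-t$.

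Take $\zeta$ from Proposition \ref{ray}. By Hartogs' lemma, for large $k$,
\[
\phi^k\circ\gamma_3^\zeta\le\phi^k_3\circ\gamma^\zeta_3\le\phi_*+1 .
\]
Thus $\phi^k\circ\gamma^\zeta_3-1$ is a translate of $\phi^k$ lying below $\phi_*$. Its energy is $-t_k+2\ge-d_k+1$, which contradicts the definition of $d_k$.
\end{proof}

\begin{corollary}\label{Lp}
Given $C'$ and an eigenfunction $s\in R$, there is $C$ such that for all large $j$ we have $\|s\|_\phi\le C$ whenever $\phi\le\phi_*$ and $\bE_j(\phi)\ge-C'$.
\end{corollary}
\begin{proof}
A sequence of counterexamples with $j\to\infty$ has an $L^1$ cluster point. It is tame by Lemmas \ref{energy}(2) and \ref{slope}(2). This contradicts (DK) and \eqref{norm}.
\end{proof}

\section{Uniform bounds on the potentials}
Constants $C$ are independent of $j$, while $C_j$ may depend on $j$. We write $V$ for the generator of $\gamma^{\xi_j}_t$.

\subsection{Solitons on the compactifications}
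\begin{proposition}\label{cut}
For large $j$ there is a bounded psh metric $\varphi_j$ on $L_j$ which solves, in the sense of $\MA_{g_j}$,
\begin{equation}\label{eqj}
e^{-f_j}\omega_j^n=c_je^{-\varphi_j},\qquad C^{-1}\le c_j\le C .
\end{equation}
It satisfies $\varphi_j\le\psi_{j_0}$ on $U$. For each $s\in R_m$, the integrals $\int|s|^2e^{-(m+1)\varphi_j}$ are bounded as $j\to\infty$.
\end{proposition}
\begin{proof}
The functional $\bL-E^j$ is nonpositive at $\psi_j$. Take a minimizing sequence of continuous psh metrics $\varphi$ on which it is nonpositive. By Lemma \ref{energy}(4), Theorem \ref{proper} applies to their gauges. After translation we have $\varphi\le\psi_{j_0}$ on $U$, and Corollary \ref{Lp} gives $-C\le\bL(\varphi)\le0$. Hence $E^j(\varphi)\ge-C$.

The sequence thus lies in a set of bounded supremum and bounded energy on $(\bar X,L_j)$. Such a set is $L^1$-compact, $\bL$ is continuous on it, and a minimizer of $\bL-E^j$ satisfies $\MA_{g_j}(\varphi)=e^{-\varphi}/\int e^{-\varphi}$ \cite{BBEGZ,BWN,HL}. These facts require only that $e^{-\psi_j}$ have an $L^p$ density, $p>1$, on a resolution. They do not require an effective boundary.

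So a minimizer $\varphi_j$ exists and solves \eqref{eqj}. It is bounded by \cite{EGZ}. Its gauge lies below $\phi_*$ and has $\bE_j\ge-C$, so Corollary \ref{Lp} gives the last assertion.
\end{proof}

Since the moment map takes values in $P$ and $\xi_j\to\xi$, we have $f_j\ge-C$.

Let $\tilde X\to\bar X$ be an equivariant log resolution that is an isomorphism over $X_\reg$. Choose an effective $\Q$-divisor $F$ with support $\Xi=\tilde X\setminus X_\reg$ such that $L_{j_0}-F$ is ample. For a suitable metric on $F$, put $\ell=\log|s_F|^2\le0$ and $\psi=\bar\psi_{j_0}+\ell$. Then $\ho=\ddb\psi$ extends from $X_\reg$ to a K\"ahler form on $\tilde X$. The Hamiltonian of $\psi$ is bounded, because $s_F$ is an eigensection.

We record some local formulas. Let $\omega$ be an invariant K\"ahler metric with Hamiltonian $f$. Put $\nu=e^{-f}\omega^n$, and define $\kappa$ by $L_V\nu=-\kappa\nu$. Put $h=V(f)=|\partial f|^2$ and $\Delta_f=\tr_\omega\ddb-V$. Then
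\begin{gather}
\Delta_f\log\tr_{\ho}\omega\ge-\frac{\tr_{\ho}\Ric(\nu)}{\tr_{\ho}\omega}-K_0\tr_\omega\ho-K_0,\label{AY}\\
\Delta_ff=-\kappa,\qquad\Delta_fh=|\partial\bar\partial f|^2-V\kappa,\qquad\Delta_f\log h\ge-V\kappa/h,\label{Boch}
\end{gather}
with $K_0$ independent of $j$.

The first formula is the Aubin-Yau inequality, combined with $\Ric(\omega)=\Ric(\nu)-L_V\omega$ and $\tr_{\ho}L_V\omega\ge V(\tr_{\ho}\omega)-K_0\tr_{\ho}\omega$. For the others, differentiate $\nu$ twice along $V$ and use $|\partial h|^2\le h|\partial\bar\partial f|^2$.

\begin{lemma}\label{qual}
The form $\omega_j$ is a smooth K\"ahler metric on $X_\reg$. There
\[
|f_j|+V(f_j)\le C_j,\qquad\tr_{\ho}\omega_j\le C_je^{-a\ell},
\]
where the exponent $a$ is independent of $j$.
\end{lemma}
\begin{proof}
We use P\u aun's method \cite{Pa}, keeping track of the exponent. Write $e^{-\bar\psi_j}=e^{p^+-p^-}\ho^n$. Up to a smooth term in $p^+$, the functions $p^\pm$ are nonnegative combinations of the $\log|s_i|^2$, where the $s_i$ define the components of $\Xi$. The coefficients in $p^-$ are less than $1$.

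Define $p^\pm_\epsilon$ by replacing $|s_i|^2$ with $|s_i|^2+\epsilon$. Then $\ddb p^+_\epsilon\ge-C_j\ho$ and $\ddb p^-_\epsilon\ge-K_1\ho$, with $K_1$ independent of $j$. Since $V\log|s_i|^2$ is smooth, $Vp^\pm_\epsilon$ and $V^2p^\pm_\epsilon$ are bounded by $C_j$.

Choose smooth functions $w_\epsilon$ decreasing to $\varphi_j-\bar\psi_j$, with $\omega'=\theta_j+\epsilon\ho+\ddb w_\epsilon\ge0$. By the weighted Calabi-Yau theorem \cite{Zh,BWN,HL}, there is a smooth K\"ahler metric $\omega=\theta_j+\epsilon\ho+\ddb u$, with $\sup u=0$, such that
\[
e^{-f}\omega^n=c_\epsilon e^{p_\epsilon^+-p_\epsilon^--w_\epsilon}\ho^n .
\]
Hamiltonians take values in bounded polytopes, so $f$, $Vu$ and $Vw_\epsilon$ are bounded by $C_j$. The right side is bounded in $L^p$ for some $p>1$. Hence $|u|\le C_j$ by \cite{EGZ,DP}.

Put $\Lambda=K_1\ho+\ddb p^-_\epsilon+\omega'\ge0$. Then $\Ric(\nu)\le C_j\ho+\Lambda$ and $\tr_{\ho}\Lambda\le\tr_{\ho}\omega\cdot\tr_\omega\Lambda$. By \eqref{AY}, the function
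\[
\Psi=\log\tr_{\ho}\omega+p^-_\epsilon+w_\epsilon-u+(K_0+K_1+1)(\ell-u)
\]
satisfies
\[
\Delta_f\Psi\ge\tr_\omega\ho-C_j-C_j/\tr_{\ho}\omega .
\]
It attains its maximum in $X_\reg$. At that point either $\tr_{\ho}\omega\le1$ or $\tr_\omega\ho\le C_j$. In the second case the equation gives $\tr_{\ho}\omega\le C_je^{-p^-_\epsilon}$. In both cases $\Psi\le C_j$, which gives $\tr_{\ho}\omega\le C_je^{-a\ell}$.

Next, $|\kappa|\le C_j$ and $V\kappa\le C_j+h\tr_\omega\omega'$. By \eqref{Boch},
\[
\Delta_f(\log h+w_\epsilon-u+f^2)\ge2h-C_j-C_j/h .
\]
The maximum principle gives $h\le C_j$.

Let $\epsilon\to0$. A subsequence of the $u$ converges in $C^{1,\beta}_{\rm loc}(X_\reg)$ to a bounded potential with the same weighted Monge-Amp\`ere measure as $\varphi_j$. This measure determines the potential up to a constant \cite[Theorem 2.18]{BWN}. So the estimates hold for $\varphi_j$.

A solution with bounded Laplacian and positive H\"older right side is $C^{2,\beta}$ \cite{Wa}. Schauder estimates then give smoothness.
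\end{proof}

\subsection{$L^\infty$-estimates}
\begin{lemma}\label{lower}
For each $i\ge j_0$ there is $C_i$ such that $\varphi_j\ge\psi_i-C_i$ for all large $j$.
\end{lemma}
\begin{proof}
For divisible $m$, $e^{m\psi_i}$ is comparable to $\sum|s|^2$, where $s$ runs over a basis of sections of $mL_i$. By Proposition \ref{cut}, $e^{\psi_i-\varphi_j}$ is therefore bounded in $L^{m+1}(e^{-\psi_i})$ as $j\to\infty$. By H\"older's inequality, the measures
\[
\nu_j=(1+e^{2(\psi_i-\varphi_j)})e^{-\psi_i}
\]
have densities bounded in $L^p(\tilde X)$ for some $p>1$. Their masses are also bounded below. By \cite{EGZ} there are psh metrics $w$ on $L_i$ with
\[
(\ddb w)^n=a_j\nu_j,\qquad a_j\ge C_i^{-1},\qquad|w-\psi_i|\le C_i .
\]

For $0<\delta<1/2$ put $w_\delta=(1-\delta)w+\delta\psi$. The function $w_\delta-\varphi_j$ tends to $-\infty$ along $\Xi$, so it attains its maximum at some $x\in X_\reg$.

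The metric $w_\delta$ is convex along the flow of $V$, and $w_\delta\le\bar\psi_i+C_i$. So its slopes are at most $C_i$. Up to a constant, $\varphi_j$ touches $w_\delta$ from above at $x$. Hence $f_j(x)\le C_i$.

Pluripotential subsolutions with continuous right side are viscosity subsolutions \cite[Proposition 1.3]{EGZ2}. So at $x$,
\[
2^{-n}a_je^{\psi_i-2\varphi_j}\le\omega_j^n=c_je^{f_j-\varphi_j}\le C_ie^{-\varphi_j}.
\]
Thus $\psi_i-\varphi_j\le C_i$ at $x$, and so $w_\delta-\varphi_j\le C_i$ everywhere. Let $\delta\to0$.
\end{proof}

In particular $\varphi_j-\psi\ge-\ell-C$. For the operator $\Delta_f$ of $\omega_j$ we also have
\begin{equation}\label{barrier}
\Delta_f(\varphi_j-\psi)\le C-\tr_{\omega_j}\ho-f_j\le C .
\end{equation}

\begin{lemma}\label{upper}
We have $|\partial f_j|^2\le f_j+n$. On compact subsets of $X$, the functions $f_j$ and $\varphi_j-\bar\psi_{j_0}$ are bounded uniformly in $j$.
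\end{lemma}
\begin{proof}
For $\omega_j$ we have $\kappa=f_j$. Put $q=h-f_j=\tr_{\omega_j}\ddb f_j$. By \eqref{Boch},
\[
\Delta_fq\ge q^2/n-q .
\]
By Lemma \ref{qual}, $q$ is bounded. So $q-\delta(\varphi_j-\psi)$ attains its maximum in $X_\reg$, and there $q^2/n-q\le C\delta$ by \eqref{barrier}. Letting $\delta\to0$ gives $q\le n$.

On $U$ the functions $\varphi_j-\bar\psi_{j_0}$ are uniformly bounded, by Proposition \ref{cut} and Lemma \ref{lower}. By convexity along the flow, the $f_j$ are uniformly bounded on a smaller neighbourhood $U'$ of $\pi^{-1}(o)$. Every compact set lies in $\gamma_t^{\xi_j}U'$ for some $t$ independent of $j$. Now integrate $V(f_j)\le f_j+n$ and $V(\varphi_j-\bar\psi_{j_0})\le f_j+C$ along the flow.
\end{proof}

\subsection{The Laplacian estimate}
\begin{lemma}\label{C2}
There is $a'$ independent of $j$ such that $\tr_{\ho}\omega_j\le Ce^{a'(\varphi_j-\psi)}$.
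\end{lemma}
\begin{proof}
Take $a'>\max(a,K_0+1)$ so large that $e^{-\psi}\le Ce^{-a'\ell}\ho^n$. By Lemma \ref{qual}, the function
\[
\Psi=\log\tr_{\ho}\omega_j-a'(\varphi_j-\psi)
\]
attains its maximum in $X_\reg$. Here $\Ric(\nu)=\omega_j$. So \eqref{AY} and \eqref{barrier} give $\tr_{\omega_j}\ho+a'f_j\le C$ at the maximum. Since $f_j\ge-C$, both terms are bounded there. By \eqref{eqj}, at this point
\[
\tr_{\ho}\omega_j\le C\,\omega_j^n/\ho^n\le Ce^{-(\varphi_j-\psi)-a'\ell}.
\]
Together with $\varphi_j-\psi\ge-\ell-C$, this gives $\Psi\le C$.
\end{proof}

\section{Existence of K\"ahler-Ricci shrinkers}
\begin{theorem}\label{exist}
If $(X,\xi)$ is K-polystable, then it has a shrinker with $|\partial f|^2\le f+n$. When $X$ is smooth, this shrinker is complete.
\end{theorem}
\begin{proof}
By Lemmas \ref{lower}--\ref{C2}, \cite{Wa} and Schauder estimates, a subsequence of the $\varphi_j$ converges smoothly on compact subsets of $X_\reg$. The limit $\varphi$ is a locally bounded psh metric on $-K_X$, and it is K\"ahler on $X_\reg$. After adding a constant it solves \eqref{eq}. It satisfies $|\partial f|^2\le f+n$.

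By Lemma \ref{lower}, $\varphi\ge\psi_i-C_i$ for every $i$. So $f\to+\infty$ at infinity by Lemma \ref{growth}. Finally, $\sqrt{f+n+1}$ has bounded gradient. Hence a curve in $X_\reg$ that leaves every compact subset of $X$ has infinite length.
\end{proof}

\section{Uniqueness and the converse}
We no longer assume K-polystability. Let $T$ be the torus generated by $\xi$, and take $\xi_j=\xi$ in Section 2.

\begin{proposition}\label{min}
The gauge $\phi$ of a shrinker $\varphi$ has finite energy and minimizes $\bL-\bE$ among metrics of finite energy. Moreover $b=\chi_0$.
\end{proposition}
\begin{proof}
By Lemma \ref{growth}, $\varphi\ge\psi_j-C_j$ for all $j$, and $f^\eta\to\infty$. For large $j$ put
\[
\varphi^j=\inf_{t>0}\big((\gamma^\eta_{-t})^*\varphi+jt\big).
\]
This metric is psh by Kiselman's principle. It is bounded on $L_j$: the lower bound comes from $\varphi\ge\psi_j-C_j$, and the upper bound from flowing back to $\bar U$.

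On $X_\reg$ the metric $\varphi^j$ is $C^{1,1}$. It equals $\varphi$ on $N_j=\{f^\eta\le j\}$, and elsewhere it is affine along $\gamma^\eta$. Therefore
\[
\MA_{g_j}(\varphi^j)=\frac{1_{N_j}e^{-\varphi}}{\int_{N_j}e^{-\varphi}}\le r_j\frac{e^{-\varphi^j}}{\int e^{-\varphi^j}},\qquad r_j=\frac{\int e^{-\varphi^j}}{\int_{N_j}e^{-\varphi}}\to1 .
\]

Let $B\subset\Omega_\varphi$ be a polydisc. Then $\psi_{B,j}\ge\varphi^j$. So the geodesic on $L_j$ from $\varphi^j$ to $\psi_{B,j}$ has bounded initial velocity $\dot\varphi\ge0$. The functional $E^j$ is concave, and it is affine on this geodesic, while $\bL$ is convex on it. Hence
\[
E^j(\psi_{B,j})-E^j(\varphi^j)\le\int\dot\varphi\,\MA_{g_j}(\varphi^j)\le r_j\big(\bL(\psi_{B,j})-\bL(\varphi^j)\big).
\]
By Lemma \ref{energy}(4) and $\bL(\psi_{B,j})\le\bL(\phi_B)$, this implies
\[
\bE_j(\phi_B)-r_j\big(\bL(\phi_B)-\bL(\varphi^j)\big)\le\bE_j(\phi).
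\]
Let $j\to\infty$ and use Lemma \ref{energy}(2). We get $\bE(\phi)>-\infty$ and $(\bL-\bE)(\phi)\le(\bL-\bE)(\phi_B)$.

The first factor of $\hT$ preserves $\bL-\bE$ and moves any polydisc into $\Omega_\varphi$. So the inequality holds for all polydiscs, and it passes to decreasing limits. Since $\bL-\bE$ is bounded below on $\hT$-orbits, $b=\chi_0$.
\end{proof}

\begin{proposition}\label{rigid}
Let $\phi_t$, $0\le t\le t_0$, be an $L^1$-continuous subgeodesic of tame metrics along which $\bL$ is affine. Then the algebra $R$ has an $\R$-grading, compatible with $\hT$, whose pieces are orthogonal for every $\|\cdot\|_{\phi_t}$. For $s$ of weight $\lambda$ in this grading,
\[
\|s\|^2_{\phi_t}/\|1\|^2_{\phi_t}=e^{-\lambda t}\,\|s\|^2_{\phi_0}/\|1\|^2_{\phi_0}.
\]
\end{proposition}
\begin{proof}
Rescale $t$ and add an affine function of $t$, so that $t_0=1$ and $\|1\|_{\phi_t}=1$. All norms are continuous in $t$ by (DK). Let $\nu_t$ be the probability measure on $Z$ proportional to $e^{-\phi_t}$. For eigenfunctions $s_1,s_2$ of degrees $d_1,d_2$ and real numbers $\lambda_1,\lambda_2$, put
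\[
u_i=\log|s_i|^2-d_i\phi_t+\lambda_it .
\]

We claim that $\int\kappa(u_1,u_2)\,d\nu_t$ is convex in $t$ whenever $\kappa\ge0$ is convex and nondecreasing in each variable. By monotone convergence we may assume $\kappa$ is Lipschitz. It is then a supremum of affine functions with bounded nonnegative slopes. So $\phi_t+\epsilon\kappa(u_1,u_2)$ is a subgeodesic for small $\epsilon>0$. By (B),
\[
\epsilon^{-1}\big(\bL(\phi_t+\epsilon\kappa(u_1,u_2))-\bL(\phi_t)\big)
\]
is convex in $t$. Letting $\epsilon\to0$ proves the claim.

Choose a basis $s_i$ of $R_\chi$ that is orthonormal at $t=0$ and orthogonal at $t=1$, and write $\|s_i\|^2_{\phi_1}=e^{-\lambda_i}$. The claim with $\kappa=e^x$ gives $\|s_i\|^2_{\phi_t}\le e^{-\lambda_it}$. By (B), the Gram determinant is at least $e^{-t\sum\lambda_i}$. Hadamard's inequality now shows that the basis is orthogonal for all $t$, with $\|s_i\|^2_{\phi_t}=e^{-\lambda_it}$. This defines the grading as a decomposition of vector spaces.

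It remains to prove that it is multiplicative. Let $s_1,s_2$ be two such basis elements, of any $\hT$-weights. Then $\int(e^{u_1}+e^{u_2})\,d\nu_t$ is constant. For $\theta\in C_c^\infty(\R^2)$ and small $\epsilon$, the claim applies to both functions $e^x+e^y\pm\epsilon\theta$. So $\int\theta(u_1,u_2)\,d\nu_t$ is affine in $t$.

Let $\theta$ increase to $e^{x+y}$. We find that $e^{(\lambda_1+\lambda_2)t}\|s_1s_2\|^2_{\phi_t}$ is affine. Expanding $s_1s_2$ in the orthogonal basis shows that this function is a positive combination of exponentials. So all their exponents vanish, and $s_1s_2$ has weight $\lambda_1+\lambda_2$.
\end{proof}

\begin{theorem}\label{unique}
Any two shrinker metrics on $(X,\xi)$ differ by an element of $\Aut(X,\xi)$.
\end{theorem}
\begin{proof}
Join the gauges of the two shrinkers by the geodesic $\phi_t$, $0\le t\le1$. Along it $\bE$ is finite and affine, and $\bL$ is convex. By Proposition \ref{min}, $\bL$ is affine.

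The path is $L^1$-continuous for $0<t<1$ by convexity. A cluster point $\phi'$ as $t\to0$ satisfies $\phi'\le\phi_0$ and $\bE(\phi')\ge\bE(\phi_0)$. Minimality gives $\bL(\phi')\ge\bL(\phi_0)$, so $\phi'=\phi_0$. The same argument works at $t=1$.

Proposition \ref{rigid} now gives an automorphism of $\hX$ commuting with $\hT$ that identifies the two $L^2$-norms up to a constant. It multiplies $\Theta$ by a constant, because the units of $R$ are constant. It descends to an element of $\Aut(X,\xi)$.

Finally, a shrinker $\varphi$ is determined by its norms. Indeed, on $X_\reg$,
\[
\varphi=\lim_m\tfrac1m\log\sum|s_i|^2,
\]
where $s_i$ is an orthonormal basis of $R_m$. The upper bound is the mean value inequality. The lower bound is H\"ormander's construction of peak sections on an affine open subset of $X_\reg$, where $\varphi$ is smooth and strictly psh. The resulting $L^2$ sections extend to $X$, and their weight components are algebraic.
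\end{proof}

\begin{theorem}\label{converse}
If $(X,\xi)$ has a shrinker, then it is K-polystable.
\end{theorem}
\begin{proof}
Let $\phi$ be the gauge of the shrinker $\varphi$. Let $v$ be the valuation attached to a special test configuration by Lemma \ref{dict}; we may assume it is divisorial. Choose polydiscs $B_i$ whose gauges decrease to $\phi$. Put
\[
\phi^i_t=\sup\nolimits^*\Big\{\frac{\log|s|^2+tv(s)}{\deg s}:\ s\text{ a nonconstant eigenfunction},\ \sup_{B_i}|s|\le1\Big\}.
\]
These subgeodesics decrease to a subgeodesic $\phi_t$ with $\phi\le\phi_t\le\phi+Ct$. By construction,
\begin{equation}\label{supv}
\sup_{\Omega_{\phi^i_t}}|s|^2\le e^{-tv(s)}\sup_{B_i}|s|^2 .
\end{equation}
Computing Chebyshev transforms in an adapted order and letting $i\to\infty$, we obtain
\[
\bE(\phi_t)\ge\bE(\phi)+tS(v).
\]

By the Schwarz lemma, $\phi_t-\phi_*\le C$ on $\D_t$. Integrating over $\D_t$ gives, for every eigenfunction $s$,
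\begin{equation}\label{low}
\|s\|^2_{\phi_t}\ge c_se^{-t(v(s)+A(v))}.
\end{equation}
The case $s=1$ and the convexity of $\bL$ give $\bL(\phi_t)\le\bL(\phi)+tA(v)$. By Proposition \ref{min}, $A(v)\ge S(v)$. So the Futaki invariant is nonnegative.

Suppose it vanishes. Then $\bL(\phi_t)=\bL(\phi)+tA(v)$. Proposition \ref{rigid} applies on every interval $[0,t_0]$, and the gradings it gives agree. Let $\operatorname{wt}(s)$ be the least weight occurring in $s$. Then $\|s\|^2_{\phi_t}$ is comparable to $e^{-t(\operatorname{wt}(s)+A(v))}$. So \eqref{low} gives $\operatorname{wt}(s)\le v(s)$.

If $s\in R_{m,\alpha}$ with $m>0$, then $s$ is bounded on $\Omega_\varphi$, because $\varphi\ge\psi_j-C_j$ for all $j$. So \eqref{supv} gives $\|s\|^2_{\phi_t}\le Ce^{-tv(s)}\|1\|^2_{\phi_t}$, that is, $\operatorname{wt}(s)\ge v(s)$. By multiplicativity, $\operatorname{wt}=v$ on all eigenfunctions.

Thus the filtration $\lambda=v-A(v)\deg$ is split by a grading of $R$ that commutes with $\hT$. The test configuration is the Proj of the Rees algebra of $\lambda$, so it is a product.
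\end{proof}

Theorems \ref{exist}, \ref{unique} and \ref{converse} together prove Theorem \ref{main}.

\begin{thebibliography}{BBEGZ}
\footnotesize
\bibitem[AJL]{AJL} V. Apostolov, S. Jubert, A. Lahdili, Weighted K-stability and coercivity with applications to extremal K\"ahler and Sasaki metrics, Geom. Topol. 27 (2023).
\bibitem[BB]{BB} R. Berman, S. Boucksom, Growth of balls of holomorphic sections and energy at equilibrium, Invent. Math. 181 (2010).
\bibitem[BBEGZ]{BBEGZ} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, K\"ahler-Einstein metrics and the K\"ahler-Ricci flow on log Fano varieties, J. Reine Angew. Math. 751 (2019).
\bibitem[BBJ]{BBJ} R. Berman, S. Boucksom, M. Jonsson, A variational approach to the Yau-Tian-Donaldson conjecture, J. Amer. Math. Soc. 34 (2021).
\bibitem[BWN]{BWN} R. Berman, D. Witt Nystr\"om, Complex optimal transport and the pluripotential theory of K\"ahler-Ricci solitons, arXiv:1401.8264.
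\bibitem[Be]{Be} B. Berndtsson, A Brunn-Minkowski type inequality for Fano manifolds and some uniqueness theorems in K\"ahler geometry, Invent. Math. 200 (2015).
\bibitem[BP]{BP} B. Berndtsson, M. P\u aun, Bergman kernels and the pseudoeffectivity of relative canonical bundles, Duke Math. J. 145 (2008).
\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, Existence of minimal models for varieties of log general type, J. Amer. Math. Soc. 23 (2010).
\bibitem[BlJ]{BlJ} H. Blum, M. Jonsson, Thresholds, valuations, and K-stability, Adv. Math. 365 (2020).
\bibitem[BLXZ]{BLXZ} H. Blum, Y. Liu, C. Xu, Z. Zhuang, The existence of the K\"ahler-Ricci soliton degeneration, Forum Math. Pi 11 (2023).
\bibitem[BE]{BE} S. Boucksom, D. Eriksson, Spaces of norms, determinant of cohomology and Fekete points in non-Archimedean geometry, Adv. Math. 378 (2021).
\bibitem[BHJ]{BHJ} S. Boucksom, T. Hisamoto, M. Jonsson, Uniform K-stability, Duistermaat-Heckman measures and singularities of pairs, Ann. Inst. Fourier 67 (2017).
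\bibitem[BoJ]{BoJ} S. Boucksom, M. Jonsson, A non-Archimedean approach to K-stability, II, J. Reine Angew. Math. 805 (2023).
\bibitem[CZ]{CZ} H.-D. Cao, D. Zhou, On complete gradient shrinking Ricci solitons, J. Differential Geom. 85 (2010).
\bibitem[CDS]{CDS} X. Chen, S. Donaldson, S. Sun, K\"ahler-Einstein metrics on Fano manifolds I--III, J. Amer. Math. Soc. 28 (2015).
\bibitem[CE]{CE} C. Cifarelli, C. Esparza, K-polystability of asymptotically conical K\"ahler-Ricci shrinkers, arXiv:2512.03323.
\bibitem[CHTX]{CHTX} Collins, Huang, Tong, Xu, Shrinking K\"ahler-Ricci solitons on toric Fano fibrations, arXiv:2609.24884.
\bibitem[CGZ]{CGZ} D. Coman, V. Guedj, A. Zeriahi, Extension of plurisubharmonic functions with growth control, J. Reine Angew. Math. 676 (2013).
\bibitem[DZ]{DZ} T. Darvas, K. Zhang, Twisted K\"ahler-Einstein metrics in big classes, Comm. Pure Appl. Math. 77 (2024).
\bibitem[DS]{DS} V. Datar, G. Sz\'ekelyhidi, K\"ahler-Einstein metrics along the smooth continuity method, Geom. Funct. Anal. 26 (2016).
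\bibitem[DK]{DK} J.-P. Demailly, J. Koll\'ar, Semi-continuity of complex singularity exponents and K\"ahler-Einstein metrics on Fano orbifolds, Ann. Sci. \'Ec. Norm. Sup\'er. 34 (2001).
\bibitem[DP]{DP} J.-P. Demailly, N. Pali, Degenerate complex Monge-Amp\`ere equations over compact K\"ahler manifolds, Internat. J. Math. 21 (2010).
\bibitem[EZ]{EZ} C. Esparza, J. Zhang, A Matsushima theorem, uniqueness, and K-polystability for K\"ahler-Ricci shrinkers, arXiv:2610.03592.
\bibitem[EGZ1]{EGZ} P. Eyssidieux, V. Guedj, A. Zeriahi, Singular K\"ahler-Einstein metrics, J. Amer. Math. Soc. 22 (2009).
\bibitem[EGZ2]{EGZ2} P. Eyssidieux, V. Guedj, A. Zeriahi, Viscosity solutions to degenerate complex Monge-Amp\`ere equations, Comm. Pure Appl. Math. 64 (2011).
\bibitem[HL]{HL} J. Han, C. Li, On the Yau-Tian-Donaldson conjecture for generalized K\"ahler-Ricci soliton equations, Comm. Pure Appl. Math. 76 (2023).
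\bibitem[JM]{JM} M. Jonsson, M. Musta\c t\u a, Valuations and asymptotic invariants for sequences of ideals, Ann. Inst. Fourier 62 (2012).
\bibitem[Ko]{Ko} J. Koll\'ar, Seifert $G_m$-bundles, arXiv:math/0404386.
\bibitem[LX]{LX} C. Li, C. Xu, Stability of valuations: higher rational rank, Peking Math. J. 1 (2018).
\bibitem[Li]{Li} Yan Li, Existence of K\"ahler-Ricci solitons on smoothable Q-Fano varieties, arXiv preprint, August 2019.
\bibitem[LSWZ]{LSWZ} Yinji Li, H. Sun, Z. Wang, X. Zhou, A solution to Berndtsson's problem and uniqueness of twisted KE currents, arXiv:2609.18141.
\bibitem[LXZ]{LXZ} Y. Liu, C. Xu, Z. Zhuang, Finite generation for valuations computing stability thresholds and applications to K-stability, Ann. of Math. 196 (2022).
\bibitem[Pa]{Pa} M. P\u aun, Regularity properties of the degenerate Monge-Amp\`ere equations on compact K\"ahler manifolds, Chin. Ann. Math. Ser. B 29 (2008).
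\bibitem[PT]{PT} M. P\u aun, S. Takayama, Positivity of twisted relative pluricanonical bundles and their direct images, J. Algebraic Geom. 27 (2018).
\bibitem[Pr]{Pr} Properness of the Ding functional implies the existence of a shrinker on a resolution of a K\"ahler cone, arXiv:2612.15696.
\bibitem[SSY]{SSY} C. Spotti, S. Sun, C. Yao, Existence and deformations of K\"ahler-Einstein metrics on smoothable $\Q$-Fano varieties, Duke Math. J. 165 (2016).
\bibitem[SZ]{SZ} S. Sun, J. Zhang, K\"ahler-Ricci shrinkers and Fano fibrations, arXiv:2410.09661.
\bibitem[Ti]{Ti} G. Tian, K-stability and K\"ahler-Einstein metrics, Comm. Pure Appl. Math. 68 (2015).
\bibitem[WZ]{WZ} F. Wang, X. Zhu, Singular K\"ahler-Ricci solitons and complete gradient shrinking K\"ahler-Ricci solitons on non-compact manifolds, arXiv:2611.21051.
\bibitem[Wa]{Wa} Y. Wang, On the $C^{2,\alpha}$ regularity of the complex Monge-Amp\`ere equations, Math. Res. Lett. 19 (2012).
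\bibitem[WN]{WN} D. Witt Nystr\"om, Transforming metrics on a line bundle to the Okounkov body, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).
\bibitem[Xu]{Xu} C. Xu, A minimizing valuation is quasi-monomial, Ann. of Math. 191 (2020).
\bibitem[Zh]{Zh} X. Zhu, K\"ahler-Ricci soliton typed equations on compact complex manifolds with $C_1(M)>0$, J. Geom. Anal. 10 (2000).
\end{thebibliography}
\end{document}
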